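\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1}: \textit{#2}}
\newcommand{\parttitle}[1]{\bigskip\noindent\textbf{\large #1}}

\begin{document}
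\title{Free boundary regularity for semilinear PDE with obstacle under H\"ormander condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Sobolev solutions of semilinear parabolic PDE's with obstacle, when the operator is degenerate and satisfies H\"ormander's bracket condition, of any step and with the drift included. We prove the optimal regularity of the solution, and we extend Caffarelli's dichotomy to all these operators. If the diffusion starts from a nondegenerate free boundary point, the probability of finding it in the contact set after a short time tends either to $0$ or to $1/2$. In the second case the free boundary is a $C^\infty$ hypersurface near the point. As an application, the exercise boundary of the American call on an arithmetic average is $C^\infty$.
\end{abstract}

\noindent\textbf{Key words:} Partial differential equation with obstacle, reflected backward stochastic differential equation, free boundary, H\"ormander condition, American Asian option.

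\medskip
\noindent\textbf{AMS Classification:} 35R35, 35H10, 60H30, 60G40

\section{Introduction}

Backward stochastic differential equations (BSDE's) go back to Bismut \cite{Bi} in the linear case and to Pardoux and Peng \cite{PP} in general. They represent the solution of a semilinear parabolic PDE along the paths of a diffusion $X$, with drift $b$, diffusion matrix $\sigma$ and generator $\mathcal L$. This representation needs no ellipticity. Barles and Lesigne \cite{BL}, and then Bally and Matoussi \cite{BM}, used it to study solutions in Sobolev spaces where only the derivatives $\sigma^*\nabla u$ are required to exist.

El Karoui, Kapoudjian, Pardoux, Peng and Quenez \cite{EKPPQ} added an obstacle $h$. Their reflected BSDE reads
\[
\left\{
\begin{split}
&Y_s=g(X_T)+\int_s^Tf(r,X_r,Y_r,Z_r)dr+K_T-K_s-\int_s^TZ_rdB_r,\\
&Y_s\ge h(s,X_s),\qquad \int_t^T(Y_s-h(s,X_s))dK_s=0 .
\end{split}\right.
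\]
The corresponding PDE has two unknowns, a function $u$ and a positive measure $\nu$:
\begin{equation}\label{opde}
(\partial_t+\mathcal L)u+f(t,x,u,\sigma^*\nabla u)+\nu=0,\qquad u\ge h,\qquad \nu(\{u>h\})=0 .
\end{equation}
Bally, Caballero, El Karoui and Fernandez \cite{BCEF} constructed its Sobolev solution for Lipschitz $f$ and related $\nu$ to $K$. Matoussi and Xu \cite{MX} did the same when $f$ is only monotone in $y$. In both papers $\sigma$ may degenerate.

These results do not describe the set $\{u=h\}$ which carries $\nu$. In applications this set is the main unknown: it is the exercise region of an American option, and its boundary, the free boundary, gives the optimal stopping rule. Degenerate operators occur as soon as the payoff depends on the past. For an Asian option the state is the price together with its time integral, and the noise reaches the second coordinate only through the drift (see Pascucci \cite{Pa}).

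For the Laplacian and the heat operator, the free boundary is described by the theory of Caffarelli \cite{Ca}, completed by Kinderlehrer and Nirenberg \cite{KN} and by Caffarelli, Petrosyan and Shahgholian \cite{CPS}. At a free boundary point, either the contact set has density zero or the free boundary is locally a smooth hypersurface.

Much less is known for degenerate operators. Optimal regularity of $u$ was proved by Danielli, Garofalo and Salsa \cite{DGS} for sub-Laplacians on Carnot groups, and by Frentz, Nystr\"om, Pascucci and Polidoro \cite{FNPP} for Kolmogorov operators. Danielli, Garofalo and Petrosyan \cite{DGP} showed that in groups of step two the free boundary is $C^{1,\alpha}$ where the contact set is thick. For the operator $\Delta_v-\partial_t-v\cdot\nabla_x$, Bowman \cite{Bo} showed under a thickness condition that it is a graph which is $\frac12$-H\"older in $(t,x)$. In optimal stopping, continuity and Lipschitz continuity of the boundary have been obtained under structural assumptions, see Peskir \cite{Pe} and De Angelis and Stabile \cite{DAS}.

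In this paper we treat every operator $\partial_t+\mathcal L$ with smooth coefficients which satisfies H\"ormander's condition. No group structure is assumed, the brackets may have any length, and they may involve the drift. The obstacle and the coefficient $f$ are smooth. Put $\lambda=-(\partial_t+\mathcal L)h-f(\cdot,h,\sigma^*\nabla h)$. We prove the following.
\begin{itemize}
\item The second derivatives of $u$ along the columns of $\sigma$ are locally bounded, and $\nu=\lambda1_{\{u=h\}}dtdx$ (Theorem \ref{mr1}).
\item If $(t,x)$ is a free boundary point and $\lambda(t,x)>0$, then
\[
\lim_{s\downarrow t}\PP\big(u(s,X^{t,x}_s)=h(s,X^{t,x}_s)\big)\quad\text{exists and equals $0$ or $\tfrac12$.}
\]
If it equals $\frac12$, then near $(t,x)$ the free boundary is a $C^\infty$ hypersurface in all the variables, and $u$ is $C^\infty$ up to it (Theorem \ref{mr2}).
\item For the American call on an arithmetic average, the second case holds at every point of the exercise boundary (Corollary \ref{asian}).
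\end{itemize}
To our knowledge the second statement is new already for the Kolmogorov operator and for Carnot groups of step at least three. We do not study the fine structure of the set where the limit is $0$.

The classical proof differentiates the equation, shows that the free boundary is Lipschitz and then $C^{1}$, and ends with a hodograph transform. For a general H\"ormander operator no derivative commutes with the equation, and an intrinsic $C^{1,\alpha}$ surface need not be Lipschitz. We therefore do not differentiate the solution near the free boundary. We first show that the blow-up limits, which live on a nilpotent group, solve the obstacle problem for the ordinary heat operator. In step two this reduction is an idea of \cite{DGP}. We then expand $u$ to every order at each flat point, and only at the end pass to Euclidean regularity.

Several other tools are borrowed. We use the lifting of Rothschild and Stein \cite{RS} and the gradient bounds of Kusuoka and Stroock \cite{KS,Ku}. Quadratic growth is proved by blow-up as in \cite{CPS,FNPP}. Improvement of flatness by linearization follows De Silva \cite{DS} and Andersson \cite{An}, and its use at higher order is in the spirit of De Silva and Savin \cite{DSS}. The combination of blow-up with a Liouville theorem proved by iterated differences follows Ros-Oton and Serra \cite{RSe}.

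The paper is organized as follows. Section 2 contains the assumptions and definitions. Section 3 collects the linear tools. We prove the regularity of the solution in Section 4 and that of the free boundary in Section 5. The Appendix contains the proofs of the uniform interior estimates and of the Liouville theorem.

\section{Notations and preliminaries}

Let $O$ be an open subset of $\R\times\R^d$, with points $p=(t,x)$. Given $b:O\to\R^d$ and $\sigma:O\to\R^{d\times m}$, with columns $\sigma_1,\dots,\sigma_m$, we put
\[
V_i=\sigma_i\cdot\nabla\quad(1\le i\le m),\qquad V_0=\partial_t+\Big(b-\frac12\sum_{i=1}^mV_i\sigma_i\Big)\cdot\nabla ,
\]
so that
\[
\A:=\partial_t+\mathcal L=\partial_t+b\cdot\nabla+\frac12\mathrm{tr}(\sigma\sigma^*D^2)=V_0+\frac12\sum_{i=1}^mV_i^2 .
\]
We use the following notations. Derivatives are taken in the sense of distributions.
\begin{itemize}
\item $Vv=(V_1v,\dots,V_mv)=\sigma^*\nabla v$.
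\item $\W(U)$ is the set of functions $v$ on the open set $U$ such that $v$ and $Vv$ are continuous and $\A v\in\LL^\infty_{loc}$.
\item $\X^p_s=(t+s,X^{t,x}_{t+s})$, $s\ge0$, is the diffusion with generator $\A$ started at $p$. It is stopped on leaving a compact neighbourhood of $p$, whose choice plays no role.
\item $|\cdot|$, $C^\alpha$, $H^a$ and $H^{a,\kappa}$ are the Euclidean norm and the Euclidean H\"older, Sobolev and Bessel potential spaces. The constants $c,C>0$ may change from line to line.
\end{itemize}

\begin{assumption}\label{hor}
$b$ and $\sigma$ are $C^\infty$ in $O$, and the Lie algebra generated by $V_0,V_1,\dots,V_m$ has rank $d+1$ at every point of $O$.
\end{assumption}

\begin{assumption}\label{data}
$h\in C^\infty(O)$ and $f\in C^\infty(O\times\R\times\R^m)$. Moreover $|f(p,y,z)|\le C(1+|z|)$, locally uniformly in $(p,y)$.
\end{assumption}

\begin{definition}\label{sol}
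A pair $(u,\nu)$ is a Sobolev solution in $O$ of the PDE with obstacle associated to $(f,h)$ if

(i) $u$ is continuous, $u\ge h$ and $Vu\in\LL^2_{loc}(O)$;

(ii) $\nu$ is a positive Radon measure carried by $\{u=h\}$;

(iii) $\A u+f(\cdot,u,Vu)+\nu=0$ in the sense of distributions.
\end{definition}

\begin{remark}
This is the local form of the notion of solution in \cite{BCEF,MX}. Our results apply to the solutions constructed there, on every open set where $u$ is continuous and the two assumptions hold. For continuity of $u$, see \cite{EKPPQ}. Monotonicity in $y$ serves for existence and is not needed below. Time independent solutions for a sub-Laplacian on any Carnot group are also covered.
\end{remark}

The contact set, the free boundary and its nondegenerate part are
\[
\Lambda=\{u=h\},\qquad\Gamma=O\cap\partial\Lambda,\qquad\Gamma_+=\Gamma\cap\{\lambda>0\},\qquad\text{where }\lambda=-\A h-f(\cdot,h,Vh).
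\]
We put $w=u-h$ and $F(p,a,z)=-\A h(p)-f(p,h(p)+a,Vh(p)+z)$. Then
\begin{equation}\label{eqw0}
w\ge0,\qquad \A w=F(\cdot,w,Vw)-\nu,\qquad F(\cdot,0,0)=\lambda .
\end{equation}

\begin{definition}
A point $p\in\Gamma$ is regular if there is a $C^\infty$ function $\psi$ such that $V\psi(p)\neq0$ and $\Lambda=\{\psi\le0\}$ near $p$.
\end{definition}

\section{Lifted diffusion and rescaled vector fields}

All the statements below are local, and we work near a fixed point $p_0\in O$. We first recall the linear regularity theory. Part (i) is in \cite[\S18]{RS} and part (ii) is in \cite[\S22.2]{Ho}.

\begin{proposition}\label{lin}
There is $\epsilon_0\in(0,1)$ such that the following holds near $p_0$.

(i) If $1<\kappa<\infty$ and $v,\A v\in\LL^\kappa_{loc}$, then $v\in H^{\epsilon_0,\kappa}_{loc}$, and $V_0v$, $V_iv$, $V_iV_jv\in\LL^\kappa_{loc}$ for $1\le i,j\le m$.

(ii) The operator $\A$ is hypoelliptic. If $v$ is supported in a fixed compact set and $v,\A v\in H^a$, then
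$\|v\|_{H^{a+\epsilon_0}}+\|Vv\|_{H^{a+\epsilon_0}}\le C_a(\|\A v\|_{H^a}+\|v\|_{H^a})$.
\end{proposition}

If $v$ is continuous, $Vv$ and $\A v$ are in $\LL^2_{loc}$, and $\beta\in C^2(\R)$, then
\begin{equation}\label{chain}
\A\beta(v)=\beta'(v)\A v+\tfrac12\beta''(v)|Vv|^2 .
\end{equation}
This follows by mollifying the identity $V_0v=\A v-\frac12\sum V_i(V_iv)$ and applying Friedrichs' commutator lemma to $v$ and to each $V_iv$.

Give weight $2$ to $V_0$ and weight $1$ to $V_1,\dots,V_m$. The weight $|I|$ of an iterated bracket $V_I$ is the sum of the weights of its entries. Choose $\ell\ge2$ such that the brackets of weight at most $\ell$ span $\R^{1+d}$ at $p_0$. Let $\mathfrak g$ be the free Lie algebra on generators $\hV_0,\dots,\hV_m$, modulo the brackets of weight larger than $\ell$. We view it as the algebra of left invariant fields of the simply connected group $G$.

Fix a basis $(\hV_I)$ of brackets which contains the generators, and identify $G$ with $\R^N$ by the exponential coordinates $\xi=(\xi_I)$. The coordinates $t=\xi_0$ and $y=(\xi_1,\dots,\xi_m)$ are additive under the group law. With $\xi^{(j)}$ the vector of the coordinates of weight $j$, put
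\[
\delta_r\xi=(r^{|I|}\xi_I),\qquad\|\xi\|=\max_j|\xi^{(j)}|^{1/j},\qquad B_r=\{\|\xi\|<r\}.
\]
The degree of a polynomial on $G$ always means its degree for the dilations $\delta_r$. The \emph{model operator} is $\hA=\hV_0+\frac12\sum\hV_i^2$. It is left invariant and homogeneous of degree two. On functions of $(t,y)$ it acts as $\partial_t+\frac12\Delta_y$.

The next statement is the lifting and approximation theorem of \cite{RS}. For the version with a drift, see also \cite{BB}.

\begin{proposition}\label{lift}
One can add $N-d-1$ variables $x'$, and add to each $V_i$ a smooth combination of the derivatives in $x'$, so that the new fields have the following properties near $(p_0,0)$.

(i) The maps $\Phi_p(\xi)=\exp(\sum\xi_IV_I)\,p$ are charts which depend smoothly on $p$, and $\rho(p,q)=\|\Phi_p^{-1}(q)\|$ is a quasi-distance.

(ii) Let $V_i^{p,r}$ be the pull-back by $\Phi_p\circ\delta_r$ of $rV_i$ for $i\ge1$, and of $r^2V_0$ for $i=0$. Then $V_i^{p,r}\to\hV_i$ in $C^\infty_{loc}(G)$ as $r\to0$, uniformly in $p$.
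\end{proposition}

A Sobolev solution, extended as a constant in $x'$, is a Sobolev solution for the lifted operator. Its contact set is the cylinder over $\Lambda$, and the lifted diffusion projects onto $\X$. Hence Theorems \ref{mr1} and \ref{mr2} for the lifted problem imply the same theorems for the original one. \emph{From now on we suppose that the fields have been lifted.}

For a function read in the chart $\Phi_p\circ\delta_r$, the symbols $V$, $\A$ and $\W$ refer to the rescaled fields $V^{p,r}_i$. The model is a particular case of our setting, in which $V_i^{p,r}=\hV_i$ for all $p$ and $r$.

Let $\Xi$ be the diffusion generated by $\hA$ and started at $0$. It has moments of all orders, and the diffusion started at $\xi$ is $\xi\,\Xi$. By Proposition \ref{lift}, the rescaled diffusions converge in law to the model one as $r\to0$, locally uniformly in the starting point. By H\"ormander's theorem,
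\begin{equation}\label{pi}
\E\int_0^\infty e^{-s}\varphi(\Xi_s)ds=\int_G\varphi(\xi)\pi(\xi)d\xi ,
\end{equation}
where the probability density $\pi$ is carried by $\{t>0\}$ and is smooth there. By scaling, the nonempty open set $\{\pi>0\}$ is invariant under dilations.

We need interior estimates which are uniform in the scale. They are proved in the Appendix.

\begin{proposition}\label{int}
(i) If $v\in\W(U)$ and $p\in U$, then $v(\X^p_s)-\int_0^s\A v(\X^p_r)dr$ is a local martingale up to the exit time from $U$.

(ii) Let $\alpha=1/(2\ell+1)$ and $U'\Subset U\Subset G$. There is $C$ such that the following holds for the rescaled fields, for all $p$ near $p_0$ and all small $r$. If $v\in\W(U)$, $|v|\le M$ and $|\A v|\le M+|Vv|$, then
\[
\|v\|_{C^\alpha(U')}+\|Vv\|_{C^\alpha(U')}\le CM .
\]
If moreover $\|\A v\|_{C^\alpha(U)}\le M$, then $|V_iV_jv|\le CM$ in $U'$ for $1\le i,j\le m$.
\end{proposition}

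Part (i) gives a pointwise maximum principle for $v\in\W$:
\begin{equation}\label{mp}
\text{if $\A v\ge c>0$ a.e. near $q$, then $v$ has no local maximum at $q$.}
\end{equation}
Note also that $Vv=0$ at a local extremum of $v\in\W$.

\begin{lemma}\label{bar}
Let $U'\Subset U\Subset G$. There are $c,C>0$ such that the following holds for the rescaled fields, for all $p$ near $p_0$ and all small $r$.

(i) Let $v\in\W(U)$, $v\ge0$, and $\A v\ge\frac12$ a.e. on $\{v>0\}$. If $q\in U'$ lies in the closure of $\{v>0\}$, then $\max_{|\xi-q|\le\varrho}v\ge c\varrho^2$ for $0<\varrho\le c$.

(ii) Let $\phi$ be smooth, with $\|\phi-y_1\|_{C^2(U)}\le c$. Let $v$ be continuous in $U$, with $|v|\le M$ and $v=0$ on $\{\phi\le0\}$. Suppose that on $\{v\ne0\}$ we have $v\in\W$ and $\mathrm{sgn}(v)\A v\ge-M-|Vv|$. Then $|v|\le CM\phi^+$ in $U'$.
\end{lemma}

\noindent\textbf{Proof.} (i) By continuity we may suppose $v(q)>0$. Take $c$ so small that $\A(c|\xi-q|^2)\le\frac14$. The maximum of $v-c|\xi-q|^2$ on the ball $\{|\xi-q|\le\varrho\}$ is positive, so it is attained in $\{v>0\}$. By \eqref{mp} it is attained on the sphere.

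(ii) Take $M=1$ and fix $\varrho<\mathrm{dist}(U',\partial U)$. For $q\in U'$ consider
\[
\Psi=2(1-e^{-\mu\phi})+\varrho^{-2}|\xi-q|^2\quad\text{on}\quad D=\{0<\phi<1/\mu,\ |\xi-q|<\varrho\}.
\]
We have $\Psi\ge|v|$ on $\partial D$. Since $|V\phi|\ge\frac12$, we also have $\A\Psi+|V\Psi|\le-c\mu^2+C(1+\mu)\le-2$ in $D$, for a large fixed $\mu$. If $\pm v-\Psi$ had a positive maximum in $D$, then $\pm v>0$ and $|Vv|=|V\Psi|$ at that point. So $\A(\pm v-\Psi)\ge\frac12$ nearby, which contradicts \eqref{mp}. Hence $|v(q)|\le\Psi(q)\le2\mu\phi(q)$ if $0<\phi(q)<1/\mu$. The other cases are trivial. \hfill$\Box$

\medskip
The last tool is a Liouville theorem in a half space, also proved in the Appendix.

\begin{proposition}\label{liou}
Let $v$ be continuous on $G$, with $v=0$ on $\{y_1\le0\}$ and $\hA v=0$ in $\{y_1>0\}$. If $\sup_{B_R}|v|\le CR^\gamma$ for all $R\ge1$, then $v$ coincides on $\{y_1\ge0\}$ with a polynomial of degree at most $\gamma$.
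\end{proposition}

\section{Regularity of Sobolev solutions under H\"ormander condition}

In this section we identify the measure $\nu$ and bound the second derivatives of $u$. No sign condition on $\lambda$ is needed.

\begin{theorem}\label{mr1}
Suppose that Assumptions \ref{hor} and \ref{data} hold, and let $(u,\nu)$ be a Sobolev solution in $O$. Then $\sigma^*\nabla u$ is continuous, $u$ is $C^\infty$ in $\{u>h\}$, and
\[
V_0u,\ V_iV_ju\in\LL^\infty_{loc}(O)\quad(1\le i,j\le m),\qquad\nu=\lambda1_\Lambda\,dtdx .
\]
\end{theorem}

The solution $u=(x_1^+)^2$, for $\A=\partial_t+\frac12\Delta$, $h=0$ and $f=-1$, shows that the second derivatives need not be continuous.

\medskip
\noindent\textbf{Proof.} The proof has four steps.

\step{1}{The equation.} Let $\beta_n$ be smooth convex functions which vanish near $0$, with $0\le\beta_n'\le1$ and $\beta_n'\to1$ on $(0,\infty)$. The function $\beta_n(w)$ vanishes near $\Lambda$, and \eqref{chain} applies in $\{w>0\}$. So $\A\beta_n(w)\ge\beta_n'(w)F$, where $F=F(\cdot,w,Vw)$. In the limit, using \eqref{eqw0},
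\[
F1_{\{w>0\}}\le\A w\le F .
\]
Thus $\A w$ is a function, and locally $|\A w|\le C(1+|Vw|)$.

Suppose that $Vw\in\LL^\kappa_{loc}$ for some $\kappa\ge2$. By Proposition \ref{lin}(i), $w\in H^{\epsilon_0,\kappa}_{loc}$, and $V_iw$ differs from $a^{-1}(w\circ e^{aV_i}-w)$ by $O(a)$ in $\LL^\kappa_{loc}$. Hence, locally,
\[
\|V_iw(\cdot+z)-V_iw\|_{\LL^\kappa}\le C(a^{-1}|z|^{\epsilon_0}+a)\le C|z|^{\epsilon_0/2}\quad\text{for }a=|z|^{\epsilon_0/2}.
\]
By Sobolev's embedding, $1/\kappa$ can be lowered by a fixed amount. After finitely many steps $Vw$ is continuous, so $w\in\W$.

Since $w\ge0$, we have $Vw=0$ on $\Lambda$. A locally integrable derivative of a function along a smooth field vanishes a.e. on the level sets of that function. So $V_0w$ and $V_iV_jw$ vanish a.e. on $\Lambda$. Therefore $\nu=\lambda1_\Lambda dtdx$ and
\begin{equation}\label{eqw}
\A w=F(\cdot,w,Vw)1_{\{w>0\}} .
\end{equation}

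\step{2}{Quadratic growth.} We claim that there are $r_0$ and $C$ such that, for $p$ near $p_0$ and $v\in\W(\Phi_p(B_{r_0}))$,
\begin{equation}\label{quad}
0\le v\le1,\quad|\A v|\le1,\quad v(p)=0\quad\Longrightarrow\quad v(\Phi_p(\xi))\le C\|\xi\|^2 .
\end{equation}
Otherwise, for each large $n$ there are $v_n$, $p_n$ and a largest $r_n<r_0$ such that $\sup_{B_{r_n}}v_n\circ\Phi_{p_n}=nr_n^2>0$. Then $r_n\le n^{-1/2}$. The functions $\tilde v_n=v_n\circ\Phi_{p_n}\circ\delta_{r_n}/(nr_n^2)$ satisfy
\[
\sup_{B_1}\tilde v_n=1,\qquad\sup_{B_R}\tilde v_n\le R^2\quad(1\le R\le r_0/r_n),\qquad|\A\tilde v_n|\le1/n .
\]
By Proposition \ref{int}, a subsequence converges locally uniformly to some $v\ge0$, with $\hA v=0$, $v(0)=0$ and $\sup_{B_1}v=1$.

By hypoellipticity and scaling, a derivative of $v$ of weight $j$ is $O(R^{2-j})$ on $B_R$. So $v$ is a polynomial of degree at most two, that is, an affine function plus a quadratic form in $y$. As $v\ge0=v(0)$, the affine part vanishes and the form is nonnegative. Its trace is zero because $\hA v=0$. Thus $v=0$, a contradiction.

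\step{3}{Second derivatives near $\Lambda$.} Let $p_0\in\Lambda$, let $q\notin\Lambda$ be close to $p_0$, and put $r=\rho(q,\Lambda)$. By \eqref{quad} and the quasi-triangle inequality, $\tilde w=r^{-2}w\circ\Phi_q\circ\delta_r$ is bounded on $B_1$, uniformly in $q$. It is positive there, so
\[
\A\tilde w=F(\Phi_q\circ\delta_r,r^2\tilde w,rV\tilde w)\quad\text{in }B_1 .
\]
The right side is bounded. By Proposition \ref{int}(ii), it is then bounded in $C^\alpha(B_{1/2})$, and $|V_iV_j\tilde w|\le C$ in $B_{1/4}$. So $V_iV_jw$ is bounded on $\{w>0\}$ near $p_0$, and it vanishes a.e. on $\Lambda$. Equation \eqref{eqw} then bounds $V_0w$.

\step{4}{Smoothness off $\Lambda$.} Let $q\notin\Lambda$ stay in a compact set, and let $\delta$ be the Euclidean distance from $q$ to $\Lambda$, truncated at a small constant. Take nested cut-off functions $\chi$ supported in the Euclidean ball of centre $q$ and radius $\delta/2$. Then
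\[
\A(\chi w)=\chi F(\cdot,w,Vw)+V\chi\cdot Vw+w\A\chi .
\]
Since $(w,Vw)$ is bounded, Moser's composition inequality bounds the $H^a$ norm of the right side by $C\delta^{-M}(1+\|\chi'(w,Vw)\|_{H^a})$. Here $a\ge0$, $\chi'$ is the preceding cut-off, and $C,M$ depend on $a$. Proposition \ref{lin}(ii) gains $\epsilon_0$ derivatives at each stage. So $w$ is smooth near $q$, and there are exponents $M_j\ge1$ such that
\begin{equation}\label{poly}
|D^jw(q)|\le C_j\,\delta^{-M_j},\qquad j\ge1 .
\end{equation}
This completes the proof. \hfill$\Box$

\section{Regularity of the free boundary under H\"ormander condition}

We now describe $\Gamma_+$. The main result of the paper is the following.

\begin{theorem}\label{mr2}
Suppose that Assumptions \ref{hor} and \ref{data} hold, and let $(u,\nu)$ be a Sobolev solution in $O$. Then $\Gamma_+$ has Lebesgue measure zero. For every $p\in\Gamma_+$ the limit
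\[
\theta(p)=\lim_{s\downarrow0}\PP(\X^p_s\in\Lambda)
\]
exists and equals $0$ or $\frac12$. It equals $\frac12$ if and only if $p$ is regular. Near such a point, $\Gamma$ is a $C^\infty$ hypersurface of $\R^{1+d}$, and $u$ is $C^\infty$ in $\{u>h\}$ up to $\Gamma$.
\end{theorem}

\begin{remark}
By Theorem \ref{mr1}, the additive functional associated with $\nu$ is $K_s=\int_0^s(\lambda1_\Lambda)(\X_r)dr$. In \cite{BCEF,MX} this functional is the increasing process of the reflected BSDE. So the mean initial rate of reflection, $\lim_{s\downarrow0}\E K_s/s$, is $\lambda(p)/2$ at the regular points of $\Gamma_+$ and $0$ at the others.
\end{remark}

\begin{remark}
Take $h=0$ and $f=-1$. For $\A=\partial_t+\frac12\Delta$, the solutions $x_1^2$ and $t^+$ show that $\theta=0$ occurs. The bracket condition cannot be dropped. Indeed, for $\A=\partial_t+\frac12\partial_{x_1}^2$ and $d=2$, the function $((x_1-g(x_2))^+)^2$ is a solution with $\theta\equiv\frac12$ for every continuous $g$.
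\end{remark}

\noindent\textbf{Proof.} Let $p_0\in\Gamma_+$. For $p\in\Gamma$ near $p_0$ put
\[
w^{p,r}=\frac{w\circ\Phi_p\circ\delta_r}{\lambda(p)r^2},\qquad F^{p,r}(\xi,a,z)=\frac{F\big(\Phi_p(\delta_r\xi),\lambda(p)r^2a,\lambda(p)rz\big)}{\lambda(p)} .
\]
Then $w^{p,r}$ solves \eqref{eqw} with the rescaled fields and with $F^{p,r}$. As $r\to0$, $F^{p,r}\to1$ in $C^\infty_{loc}$, uniformly in $p$. By \eqref{quad}, $w^{p,r}\le C\|\xi\|^2$. By Proposition \ref{int}, $w^{p,r}$ and $Vw^{p,r}$ are bounded in $C^\alpha_{loc}$. Lemma \ref{bar}(i) applies to $w^{p,r}$, in particular at $q=0$.

It follows that $\{w>0\}$ occupies a fixed proportion of each small ball $\Phi_p(B_r)$. Lebesgue's differentiation theorem for these doubling balls shows that $\Gamma_+$ is negligible.

A \emph{blow-up} at $p$ is a locally uniform limit of $w^{p,r_n}$ with $r_n\to0$. We call $p$ \emph{flat} if one of its blow-ups is $((e\cdot y)^+)^2$ for some unit vector $e\in\R^m$. In part a) we find the blow-ups at the points which are not flat. In part b) we show that flat points are regular.

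\parttitle{a) Classification of the blow-ups}

\step{1}{Global solutions.} A \emph{global solution} is a function $W\in\W(G)$ such that
\[
\hA W=1_{\{W>0\}},\qquad0\le W\le C(1+\|\xi\|^2).
\]
A blow-up $W$ satisfies $0\le\hA W\le1$, with $\hA W=1$ on $\{W>0\}$. As in Step 1 of the proof of Theorem \ref{mr1}, $\hA W=0$ a.e. on $\{W=0\}$. So $W$ is a global solution. For the same reason, a sequence of global solutions with a common constant $C$ has a subsequence which converges to a global solution. By Lemma \ref{bar}(i), no blow-up vanishes identically.

Let $W$ and $W'$ be global solutions. Then $\hA(W-W')\ge0$ on $\{W>W'\}$. Formula \eqref{chain}, Proposition \ref{int}(i) and the moment bounds for $\Xi$ give
\begin{equation}\label{sub}
(W-W')^+(\xi)\le\E(W-W')^+(\xi\,\Xi_s),\qquad s\ge0 .
\end{equation}
In particular, two global solutions which agree on $\{t>0\}$ agree everywhere.

\step{2}{A global solution with $W(0)=0$ depends only on $(t,y)$.} If $W(\eta)=0$, apply \eqref{quad} to a fixed multiple of $R^{-2}W(\eta\,\delta_R\xi)$ and let $R\to\infty$. This gives $W(\eta\xi)\le C\|\xi\|^2$, with $C$ independent of $\eta$. Let $d(\xi)=\inf\{\|\xi^{-1}\eta\|:W(\eta)=0\}$. On $\xi B_{d(\xi)}$ we have $\hA W=1$ and $W\le Cd(\xi)^2$. So, if $E\in\mathfrak g$ has weight $j\ge2$, hypoellipticity and scaling give $|EW|\le Cd^{2-j}$ on $\{W>0\}$. Consequently
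\begin{equation}\label{vert}
|W(\xi e^{aE})-W(\xi)|\le C|a|^{2/j},\qquad\xi\in G,\ a\in\R .
\end{equation}
Indeed, if $d\le|a|^{1/j}$ somewhere on the segment from $\xi$ to $\xi e^{aE}$, then both values of $W$ are at most $C|a|^{2/j}$. Otherwise we integrate the bound for $EW$.

For $j\ge2$, let $\mathfrak n_j$ be the ideal spanned by the elements of $[\mathfrak g,\mathfrak g]$ of weight at least $j$. We show by descending induction on $j$ that $W$ is invariant under $\exp\mathfrak n_j$. The case $j=2$ is our claim, and $\mathfrak n_{\ell+1}=0$.

Suppose that $W$ is invariant under $\exp\mathfrak n_{j+1}$, and let $E\in\mathfrak n_j$ have weight $j$. Since $E$ is central modulo $\mathfrak n_{j+1}$, we have $W(\xi e^{aE})=W(e^{aE}\xi)$. So $W(\cdot\,e^{aE})$ is a global solution. It is enough to prove that $W$ does not increase along $E$, because $E$ can be replaced by $-E$.

\smallskip
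\emph{The case $j\ge3$.} Fix $a>0$ and put $D=W(\cdot\,e^{aE})-W$. By \eqref{vert}, $M=\sup D$ is finite. Suppose that $M>0$, and let $D(\xi_n)\to M$. By \eqref{sub} and \eqref{pi},
\[
D(\xi_n)\le\int_GD^+(\xi_n\eta)\pi(\eta)d\eta\le M .
\]
So $D(\xi_n\,\cdot)\to M$ locally in measure on $\{\pi>0\}$. This set is open and invariant under dilations. Hence, for every integer $L$, it contains the closures of $Ue^{iaE}$, $0\le i<L$, for some nonempty bounded open set $U$. Summing over $i$, we find that
\[
W(\xi_n\eta\,e^{LaE})-W(\xi_n\eta)\longrightarrow LM\quad\text{in measure, for }\eta\in U .
\]
By \eqref{vert}, $LM\le C(La)^{2/j}$. This is false for large $L$. So $D\le0$.

\smallskip
\emph{The case $j=2$.} By \eqref{vert}, $W$ is Lipschitz along $E$. Suppose that $M=\sup_{\{W>0\}}EW$ is positive. Then all difference quotients of $W$ along $E$ are at most $M$. Choose $\xi_n\in\{W>0\}$ with $EW(\xi_n)\to M$, and put $d_n=d(\xi_n)$ and
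\[
W_n(\xi)=d_n^{-2}W(\xi_n\,\delta_{d_n}\xi).
\]
These are global solutions with a common constant, and $\hA W_n=1$ in $B_1$. A subsequence converges to a global solution $W_\infty$, smoothly in $B_1$. Thus $EW_\infty(0)=M$. The function $W_\infty$ is invariant under $\exp\mathfrak n_3$ and Lipschitz along $E$, with $EW_\infty\le M$ a.e. Apply \eqref{sub} at $\xi=0$ to $W_\infty(\cdot\,e^{aE})$ and $W_\infty$, divide by $a$, and let $a\downarrow0$. We obtain
\[
M\le\int_G(EW_\infty)^+\pi\,d\xi .
\]
The image of $\Xi$ in $G/\exp\mathfrak n_3$ consists of the time, a Brownian motion and its L\'evy areas. At positive times the last two have a strictly positive joint density, the heat kernel of a stratified group \cite{VSC}. Hence $EW_\infty=M$ a.e. on $\{t>0\}$. This contradicts $W_\infty\ge0$, and the induction is complete.

\step{3}{If $p$ is not flat, every blow-up at $p$ has the form}
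\begin{equation}\label{sing}
W=a_0t+\mathfrak q(y)\quad\text{on }\{t>0\},
\end{equation}
\textit{where $a_0\ge0$, $\mathfrak q$ is a nonnegative quadratic form, and $a_0+\frac12\Delta\mathfrak q=1$.}

By Step 2, a blow-up solves $\partial_tW+\frac12\Delta W=1_{\{W>0\}}$ in $\R^{1+m}$, with $0\le W\le C(|t|+|y|^2)$. We use the following facts about such solutions on $\{t>0\}$. They are due to Weiss \cite{We} and to Caffarelli, Petrosyan and Shahgholian \cite{CPS}, after a reversal of time.
\begin{itemize}
\item There is an energy $\mathcal E(r,W)$, nondecreasing in $r>0$. It is constant if and only if $W$ is homogeneous, that is, equal to all its rescalings $r^{-2}W(r^2t,ry)$.
\item The limits of these rescalings as $r\to0$ and as $r\to\infty$ are homogeneous solutions. Their energies are $\mathcal E(0+,W)$ and $\mathcal E(\infty,W)$ respectively.
\item The homogeneous solutions are $0$, the functions $((e\cdot y)^+)^2$, and the polynomials \eqref{sing}. Their energies are $0$, $\mathcal E_0$ and $2\mathcal E_0$ respectively, for a constant $\mathcal E_0>0$.
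\end{itemize}
Let $W_0$ be a limit of rescalings of $W$ as $r\to0$. By a diagonal argument, $W_0$ is a blow-up at $p$. If it were equal to $0$ or to $((e\cdot y)^+)^2$ on $\{t>0\}$, the same would hold on $G$ by \eqref{sub}. Both cases are excluded. So $\mathcal E(0+,W)=2\mathcal E_0\ge\mathcal E(\infty,W)$. The energy is therefore constant, and $W=W_0$ on $\{t>0\}$. This proves \eqref{sing}.

\parttitle{b) Smoothness near a flat point}

\medskip
Suppose that $p_0$ is flat. We apply the same orthogonal matrix to $(V_i)_{i\ge1}$, to $(\hV_i)_{i\ge1}$ and to $y$, keeping the charts. This changes neither $\A$ nor $\hA$, so we may suppose $e\cdot y=y_1$. Write $\xi=(y_1,\zeta)$.

Fix an integer $k\ge2$ and put $\gamma=k+\frac12$. Let $\mathcal P_j$ be the space of polynomials on $G$ of degree at most $j$, and $\mathcal Q$ the space of polynomials in $\zeta$ of degree at most $k-1$. For a polynomial $P$, let $|P|$ be the largest absolute value of its coefficients. The constants below may depend on $k$.

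\step{1}{Approximate solutions.} For $P\in\mathcal Q$ and $A\in\mathcal P_{k-2}$, put $\phi=y_1-P$ and, with the fields rescaled at $(p,r)$,
\[
\mathcal R=\A(\phi^2A)-F^{p,r}\big(\cdot,\phi^2A,V(\phi^2A)\big).
\]
Let $\mathcal T(P,A)\in\mathcal P_{k-2}$ be the part of degree at most $k-2$ of the Taylor series of $\mathcal R$ at $0$. As $r\to0$, the map $\mathcal T$ converges in $C^1_{loc}$, uniformly in $p$, to the corresponding map for $\hA$ and $F=1$. This limit vanishes at $(P,A)=(0,1)$, where its differential is
\begin{equation}\label{diff}
(Q,A')\longmapsto\hA(-2y_1Q+y_1^2A').
\end{equation}

The map $A'\mapsto\hA(y_1^2A')$ is an automorphism of $\mathcal P_{k-2}$. Indeed, let $y_1^na(\zeta)$, $n\ge2$, be the term of lowest order in $y_1$ of $y_1^2A'\neq0$. Then the term of lowest order of its image is $\frac12n(n-1)y_1^{n-2}a(\zeta)\ne0$.

By the implicit function theorem there are $\eta_0,\eta_1>0$ with the following property. For small $r$ and $|P|<\eta_0$, the equation $\mathcal T(P,A)=0$ has a unique solution $A=A_P$ with $|A-1|<\eta_1$. It is $C^1$ in $P$, with bounded derivative. We put
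\[
U_P=(\phi^+)^2A_P .
\]
Taking $\eta_0,\eta_1$ and $r$ small, we have on $B_1$
\begin{equation}\label{size}
A_P\ge\tfrac12,\qquad V_1\phi\ge\tfrac12,\qquad|\nabla\phi|\le2 .
\end{equation}
The function $U_P$ is $C^{1,1}$, and on $B_1$
\begin{equation}\label{res}
\A U_P=\big(F^{p,r}(\cdot,U_P,VU_P)+\mathcal R\big)1_{\{\phi>0\}},\qquad|\mathcal R|\le C\|\xi\|^{k-1}.
\end{equation}
We need two more properties of this family.

\emph{Scaling.} For $\varrho\le1$ put $P^{[\varrho]}=\varrho^{-1}P\circ\delta_\varrho$. If $|P|$ and $|P^{[\varrho]}|$ are less than $\eta_0$, then $\varrho^{-2}U_P\circ\delta_\varrho$ is the approximate solution attached to $P^{[\varrho]}$ at $(p,r\varrho)$. This follows from the uniqueness of $A$, since $|A_P\circ\delta_\varrho-1|\le|A_P-1|$.

\emph{Linearization.} Let $S\in\mathcal P_k$ vanish on $\{y_1=0\}$ and satisfy $\hA S=0$. Write $S=-2y_1Q+y_1^2A'$ with $Q\in\mathcal Q$ and $A'\in\mathcal P_{k-2}$. By \eqref{diff}, $A'$ is the derivative of $A_P$ in the direction $Q$, at $P=0$, for the model. Hence, locally uniformly on $G$ and uniformly in $p$,
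\begin{equation}\label{linz}
\frac{U_{P+\eta Q}-U_P}{\eta}\longrightarrow S1_{\{y_1>0\}}\qquad\text{as }(r,P,\eta)\to0 .
\end{equation}
By finite dimensionality there is $C_1$ such that $|Q|\le C_1\sup_{B_1\cap\{y_1>0\}}|S|$.

\step{2}{Expansion to order $k$.} We prove that there is $\eps_k>0$ with the following property. If $p\in\Gamma$ is near $p_0$, $r\le\eps_k$, and $|w^{p,r}-(y_1^+)^2|\le\eps_k$ on $B_1$, then there is $P\in\mathcal Q$ with
\begin{equation}\label{exp}
|P|<\eta_0,\qquad P(0)=0,\qquad|w^{p,r}-U_P|\le C\|\xi\|^\gamma\quad\text{on }B_1 .
\end{equation}

Put $\varrho_i=2^{-i}$. For small $\eps$ and $r\le\eps$, say that $P_0=0,P_1,\dots,P_j$ is an \emph{$\eps$-chain} if
\begin{equation}\label{ch}
\sup_{B_{\varrho_i}}|w^{p,r}-U_{P_i}|\le\eps\varrho_i^\gamma\quad(i\le j),\qquad|(P_{i+1}-P_i)^{[\varrho_i]}|\le C_1\eps\varrho_i^{\gamma-2}\quad(i<j).
\end{equation}
We first derive three bounds for such a chain. A coefficient of degree $n$ of $P$ is multiplied by $\varrho^{n-1}$ in $P^{[\varrho]}$, and $n\le k-1$. Hence, for $i\le j$,
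\begin{equation}\label{sum}
|(P_j-P_i)^{[\varrho_i]}|\le\sum_{l\ge i}C_1\eps\varrho_l^{\gamma-2}(\varrho_i/\varrho_l)^{k-2}\le C\eps\varrho_i^{\gamma-2}.
\end{equation}
In particular $|P_j|\le C\eps$. Next we claim that
\begin{equation}\label{small}
|P_i^{[\varrho_i]}|\le C\sqrt\eps .
\end{equation}
The nonconstant coefficients are $O(\eps)$, so only $a_i=P_i(0)/\varrho_i$ has to be bounded. Suppose that $|a_{i-1}|\le C_2\sqrt\eps$. Then $|a_i|\le2C_2\sqrt\eps+2C_1\eps$ is small, and the scaling property applies. So $\tilde w=w^{p,r\varrho_i}$ is within $\eps$ on $B_1$ of an approximate solution $(\phi^+)^2A$, which satisfies \eqref{size} and has $\phi(0)=-a_i$. Since $\tilde w(0)=0$, we get $-a_i\le\sqrt{2\eps}$. If $a_i>0$, then $\tilde w\le\eps$ on $\{|\xi|\le a_i/2\}$, and Lemma \ref{bar}(i) gives $ca_i^2/4\le\eps$. Thus $|a_i|\le C_2\sqrt\eps$ for a suitable fixed $C_2$, and \eqref{small} follows by induction.

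Finally, $U_P$ is Lipschitz in $P$ at each scale. So \eqref{ch}, \eqref{sum} and \eqref{small} give
\begin{equation}\label{multi}
\sup_{B_{\varrho_i}}|w^{p,r}-U_{P_j}|\le C\eps\varrho_i^\gamma,\qquad i\le j .
\end{equation}

\smallskip
\emph{Claim. There are $\eps>0$, as small as we wish, and $J$ such that for $r\le\eps$ every $\eps$-chain with $j\ge J$ can be extended by one term.}

Suppose not. Then for all large $n$ there are $p_n$, $r_n\le1/n$ and a $(1/n)$-chain with last index $j_n\ge n$ which cannot be extended. Put $s_n=\varrho_{j_n}$ and $\tau_n=s_n^{\gamma-2}/n$. We work with the fields rescaled at $(p_n,r_ns_n)$, and put
\[
w_n=w^{p_n,r_ns_n},\qquad U_n=s_n^{-2}U_{P_{j_n}}\circ\delta_{s_n}=(\phi_n^+)^2A_n,\qquad v_n=\frac{w_n-U_n}{\tau_n}.
\]
By \eqref{small}, $\phi_n\to y_1$ and $A_n\to1$. By \eqref{ch} and \eqref{multi},
\[
\sup_{B_1}|v_n|\le1,\qquad\sup_{B_R}|v_n|\le CR^\gamma\quad(1\le R\le1/s_n).
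\]
In particular $w_n$ and $U_n$ both tend to $(y_1^+)^2$.

Fix $R$. The following estimates hold on $B_R$ for large $n$. By \eqref{res}, the residual $\mathcal R_n$ of $U_n$ is $O(s_n^{k-1})$. This is $o(\tau_n)$, because $s_n^{k-1}/\tau_n\le n2^{-n/2}$. Write $F_n[v]=F^{p_n,r_ns_n}(\cdot,v,Vv)$. Then
\[
\tau_n\A v_n=F_n[w_n]1_{\{w_n>0\}}-(F_n[U_n]+\mathcal R_n)1_{\{U_n>0\}} .
\]
The two coefficients on the right are positive. Their difference is at most $o(\tau_n)(1+|Vv_n|)$, since $F^{p_n,r_ns_n}\to1$ in $C^1_{loc}$. Where $v_n>0$ we have $w_n>0$, and where $v_n<0$ we have $U_n>0$. Therefore
\begin{equation}\label{kato}
\begin{split}
\mathrm{sgn}(v_n)\A v_n&\ge-o(1)(1+|Vv_n|)\quad\text{on }\{v_n\ne0\},\\
|\A v_n|&\le o(1)(1+|Vv_n|)\quad\text{on }\{w_n>0,\ U_n>0\}.
\end{split}
\end{equation}

On $\{\phi_n\le0\}$ we have $w_n\le C_R\tau_n$. By Lemma \ref{bar}(i), $w_n$ vanishes on $\{\phi_n\le-C_R\sqrt{\tau_n}\}$, and so does $v_n$. The first line of \eqref{kato} and Lemma \ref{bar}(ii) now give
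\[
|v_n|\le C_R(\phi_n+C_R\sqrt{\tau_n})^+ .
\]
The second line of \eqref{kato} and Proposition \ref{int} bound $v_n$ and $Vv_n$ in $C^\alpha$ on compact subsets of $\{y_1>0\}$. Together, these bounds show that a subsequence of $v_n$ converges locally uniformly on the whole of $G$. The limit $v$ satisfies the hypotheses of Proposition \ref{liou}. So $v=S1_{\{y_1>0\}}$, with $S$ as in \eqref{linz} and $|S|\le1$ on $B_1\cap\{y_1>0\}$.

Let $Q$ correspond to $S$, and define $P_{j_n+1}$ by $(P_{j_n+1}-P_{j_n})^{[s_n]}=\tau_nQ$. The second condition in \eqref{ch} holds because $|Q|\le C_1$. By \eqref{linz} and scaling,
\[
\sup_{B_{s_n}}|w^{p_n,r_n}-U_{P_{j_n+1}}|=o(s_n^2\tau_n)=o(s_n^\gamma/n).
\]
So the first condition also holds for large $n$. The chain has been extended, and this contradiction proves the Claim.

\smallskip
Since $U_0\to(y_1^+)^2$ as $r\to0$, we can choose $\eps_k\le\eps$ so small that $P_0=\dots=P_J=0$ is an $\eps$-chain. By the Claim it extends indefinitely. By \eqref{sum}, $P_j$ converges to some $P$ with $|P|\le C\eps$. By \eqref{small}, $P(0)=0$. Letting $j\to\infty$ in \eqref{multi} gives \eqref{exp}.

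\step{3}{The free boundary is smooth.} Since $p_0$ is flat, for each $k$ we can fix $r\le\eps_k$ such that $|w^{p_0,r}-(y_1^+)^2|\le\eps_k/2$ on $B_1$. By continuity, Step 2 applies with this $r$ at every $p\in\Gamma$ close to $p_0$.

Take first $k=2$. Then $P$ is linear in $y_2,\dots,y_m$ and $A_P$ is constant. So \eqref{exp} shows that $U_P$ is a blow-up at $p$. Being a global solution, it equals $((e'\cdot y)^+)^2$ for a unit vector $e'$. Hence the flat points form a relatively open subset of $\Gamma$.

Take now $k=2n\ell$ with $n\ge2$. As $\|\xi\|\le|\xi|^{1/\ell}$ near $0$, we have $|w^{p,r}-U_P|\le C|\xi|^{2n}$. For small $\xi$, it follows from \eqref{size} that $w^{p,r}(\xi)>0$ if $\phi(\xi)>C|\xi|^n$. It follows from Lemma \ref{bar}(i) that $w^{p,r}=0$ near $\xi$ if $\phi(\xi)<-C|\xi|^n$.

We return to the original variables, $r$ being fixed. For each $p\in\Gamma$ close to $p_0$ we obtain functions $\psi_p$ and $a_p$ on a fixed neighbourhood of $p_0$. They are bounded in every $C^j$ uniformly in $p$, they satisfy $\psi_p(p)=0$ and $V_1\psi_p\ge c$, and
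\begin{equation}\label{trap}
\begin{split}
&|w(q)-a_p(q)\psi_p^+(q)^2|\le C|q-p|^{2n},\\
&w(q)>0\ \text{ if }\psi_p(q)>C|q-p|^n,\qquad w=0\text{ near }q\ \text{ if }\psi_p(q)<-C|q-p|^n .
\end{split}
\end{equation}

Choose smooth coordinates $q=(q_1,q')$ in which $V_1=\partial_{q_1}$. Then $\{\psi_p=0\}$ is a graph $q_1=g_p(q')$, with uniform bounds on the derivatives of $g_p$. For $p,q\in\Gamma$ near $p_0$, \eqref{trap} gives $|q_1-g_p(q')|\le C|q-p|^n$. Since $n\ge2$, this implies $|q-p|\le C|q'-p'|$. So $\Gamma$ meets each line $q'=\mathrm{const}$ at most once near $p_0$. It does meet it, because $w>0$ on the top and $w=0$ on the bottom of a thin cylinder around $p_0$. Thus, near $p_0$, $\Lambda=\{q_1\le g(q')\}$ for a function $g$ such that
\[
|g(q')-g_p(q')|\le C|q'-p'|^n,\qquad p=(g(p'),p').
\]
So at every point $g$ is approximated to order $n$ by a polynomial of degree $n-1$, with uniform constants. By Campanato's characterization of H\"older spaces \cite{Cam}, $g\in C^{n-1}$.

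This holds for every $n$, near every point of the open set of flat points. Hence $g$ is $C^\infty$, and $p_0$ is regular, with $\psi=q_1-g(q')$.

\step{4}{The solution is smooth up to $\Gamma$.} Let $q\in\{w>0\}$ be close to $p_0$. Let $p$ be a nearest point of $\Gamma$, and $\delta=|q-p|$. By \eqref{trap}, $|w-a_p\psi_p^2|\le C\delta^{2n}$ on the Euclidean ball of centre $q$ and radius $\delta/2$. Interpolation with \eqref{poly} on the ball of radius $\varrho=\frac12\delta^{M_{j+1}}$ gives
\[
|D^j(w-a_p\psi_p^2)(q)|\le C\big(\varrho^{-j}\delta^{2n}+\varrho\,\delta^{-M_{j+1}}\big).
\]
This is bounded if $2n\ge jM_{j+1}$. So each derivative of $w$ is bounded on $\{w>0\}$ near each flat point, and $w$ is $C^\infty$ up to $\Gamma$ there.

\parttitle{c) The dichotomy}

\medskip
If $p$ is flat, it is regular by b). If $p$ is regular, It\^o's formula shows that $s^{-1/2}\psi(\X^p_s)$ converges in law to a centred Gaussian variable of variance $|V\psi(p)|^2>0$. So $\theta(p)=\frac12$.

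Suppose that $p$ is not flat, and let $r_n\to0$. Along a subsequence, $w^{p,r_n}$ converges to a blow-up $W$ of the form \eqref{sing}. Then $w(\X^p_{r_n^2})/(\lambda(p)r_n^2)$ converges in law to $W(\Xi_1)=a_0+\mathfrak q(\mathcal N)$, where $\mathcal N$ is a standard Gaussian vector. This variable is almost surely positive. So $\PP(\X^p_{r_n^2}\in\Lambda)\to0$, and $\theta(p)=0$. \hfill$\Box$

\medskip
Any positive lower bound for $\PP(\X^p_s\in\Lambda)$ along a sequence $s\downarrow0$ therefore gives smoothness. For instance, a free boundary which is a Lipschitz graph in a direction of the noise is $C^\infty$ where $\lambda>0$. This is contained in the next corollary.

\begin{corollary}
Let $p=(t,x)\in\Gamma_+$. Let $\mathcal C\subset\R^d\setminus\{0\}$ be an open cone which meets the range of $\sigma(p)$. Suppose that, for some $c>0$, $\Lambda$ contains all the points $(t+s,x+z)$ with $z\in\mathcal C$, $|z|\le c$ and $0\le s\le c|z|$. Then $p$ is regular.
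\end{corollary}

\noindent\textbf{Proof.} The variable $s^{-1/2}(X^{t,x}_{t+s}-x)$ converges in law to $\sigma(p)\mathcal N$. So $\theta(p)\ge\PP(\sigma(p)\mathcal N\in\mathcal C)>0$. \hfill$\Box$

\medskip
We end with the American call on an arithmetic average. Let $\sigma_0,k_0>0$, $\beta\ge0$ and $\mu_0\in\R$. For $p=(t,x_1,x_2)$ in $(0,T)\times(0,\infty)^2$, put
\[
dX^1_s=\mu_0X^1_sds+\sigma_0X^1_sdB_s,\qquad dX^2_s=X^1_sds,\qquad u(p)=\sup_{t\le\tau\le T}\E\Big[e^{-\beta(\tau-t)}\Big(\frac{X^2_\tau}{\tau}-k_0\Big)^+\Big],
\]
where $X_t=x$ and $\tau$ runs over the stopping times. The function $u$ is nondecreasing in $x_1$ and in $x_2$, and the payoff does not depend on $x_1$. So the exercise region has the form $\Lambda=\{x_1\le x^*(t,x_2)\}$, with $x^*\ge0$.

\begin{corollary}\label{asian}
Every point of the exercise boundary is regular. The set $\{x^*>0\}$ is open, $x^*$ is $C^\infty$ on it, and $u$ is $C^\infty$ in the continuation region up to the exercise boundary.
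\end{corollary}

\noindent\textbf{Proof.} Since $u>0$, the set $\Lambda$ lies in $O=\{x_2>k_0t\}$, where the obstacle is $h=x_2/t-k_0$. By \cite{EKPPQ,BCEF,MX}, $u$ is a Sobolev solution in $O$ with $f=-\beta y$. Here $m=1$, $V_1=\sigma_0x_1\partial_{x_1}$ and $[V_1,V_0]=\sigma_0x_1\partial_{x_2}$, so Assumption \ref{hor} holds. Moreover
\[
\lambda=x_2/t^2-x_1/t+\beta h,\qquad V_1\lambda<0 .
\]

We first show that $\lambda>0$ on $\Lambda$, which also shows that $x^*$ is finite. Suppose that $p\in O$ and $\lambda(p)\le0$. Stop at $\tau=t+2\delta$ if $B_{t+\delta}>B_t$, and at $\tau=t+\delta$ otherwise. For small $\delta$, It\^o's formula gives
\[
w(p)\ge-\E\int_t^\tau e^{-\beta(s-t)}\lambda(s,X_s)ds\ge c\delta^{3/2}-C\delta^2>0 .
\]
So $p\notin\Lambda$. Thus $\Gamma=\Gamma_+$.

On $\{w>0\}$ the function $V_1w=V_1u$ is smooth, and $(\A-\beta)V_1u=-\sigma_0x_1\partial_{x_2}u\le0$. It is also positive there. Indeed, the optimal time satisfies $\tau>t$, and $X^2_\tau=x_2+x_1I_\tau$, where $I_\tau>0$ and the process $I$ does not depend on $x$. Using the same $\tau$ for larger $x_1$, we get
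\[
\partial_{x_1}u\ge\E\big[e^{-\beta(\tau-t)}\tau^{-1}I_\tau1_{\{X^2_\tau>k_0\tau\}}\big]>0 .
\]
So $e^{-\beta s}V_1u(\X_s)$ is a positive local supermartingale until $\X$ reaches $\Lambda$.

Suppose that some $p\in\Gamma$ is not flat. Its blow-ups have the form \eqref{sing} and are nondecreasing in $y_1$. Hence $\mathfrak q=0$, and $w^{p,r}\to t$ locally uniformly on $\{t>0\}$. Fix $R\ge4$ such that, for every $\|\eta\|\le1$, the path $(\eta\,\Xi_s)_{s\le1}$ stays in $B_R$ with probability greater than $3/4$. Let $m(r)$ be the minimum of $V_1u$ on $\Phi_p(\{t=r^2,\ \|\xi\|\le Rr\})$.

For small $r$, the function $w^{p,r}$ is positive on $\{R^{-2}\le t\le1,\ \|\xi\|\le R\}$, and $m(r)>0$. Start the rescaled diffusion at a point with $t=R^{-2}$ and $\|\xi\|\le1$. It stays in this region up to $t=1$ with probability at least $2/3$. The supermartingale property gives $m(r/R)\ge\frac12m(r)$ for small $r$. On the other hand $m(r)\le Cr$, because $Vw^{p,r}$ is locally bounded. Since $R\ge4$, iteration gives a contradiction.

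So every point of $\Gamma$ is flat, hence regular, and $\Gamma$ is transversal to $\partial_{x_1}$. The implicit function theorem and Theorem \ref{mr2} conclude the proof. \hfill$\Box$

\section{Appendix}

\subsection{Proof of Proposition \ref{int}}

We first make the fields global. Cut off $V_1,\dots,V_m$ and $V_0-\partial_t$ outside a neighbourhood of $p_0$. Then add the fields $(1-\chi)\partial_{x_j}$, where $\chi=1$ near $p_0$ and $\chi$ is supported in the region where nothing was changed. The new system has bounded derivatives of all orders, and it agrees with the old one near $p_0$. Its brackets other than $V_0$ are tangent to the sets $\{t=\mathrm{const}\}$, and finitely many of them span these directions uniformly. Hence it satisfies the condition (UFG) of \cite{Ku}: the $C_b^\infty$-module generated by these brackets is generated by finitely many of them.

Let $\Pi_s\varphi(p)=\E\varphi(\X^p_s)$, the diffusion being no longer stopped. The integration by parts formula of Kusuoka and Stroock \cite{KS,Ku} and the Cauchy--Schwarz inequality give, for smooth bounded $\varphi$,
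\begin{equation}\label{ks}
|V_{I_1}\cdots V_{I_n}\Pi_s\varphi|\le C\,s^{-(|I_1|+\dots+|I_n|)/2}\,(\Pi_s\varphi^2)^{1/2},\qquad0<s\le1 .
\end{equation}
Here the $V_{I_j}$ are any brackets other than $V_0$ itself, the fields $V_1,\dots,V_m$ included. The inequality is unchanged if we replace $V_I$ by $r^{|I|}V_I$ and $\Pi_s$ by $\Pi_{r^2s}$. We make this change and read everything in the chart $\Phi_p\circ\delta_r$. On $U$, the rescaled $V_I$ form a frame with bounded inverse, uniformly in $p$ and in small $r$.

\step{1}{Potentials.} Let $g\in C_c^\infty(U)$ and $v=-\int_0^\infty\Pi_sg\,ds$. The coordinate $t$ increases at unit speed and is bounded on $U$. So $\|v\|_\infty\le C\|g\|_\infty$ and $\A v=g$. For $0<\delta\le1$ we have $v=\Pi_\delta v-\int_0^\delta\Pi_sg\,ds$. Hence, by \eqref{ks},
\begin{equation}\label{split}
|v-\Pi_\delta v|+|Vv-V\Pi_\delta v|\le C\sqrt\delta\,\|g\|_\infty,\qquad|V\Pi_\delta v|\le C\delta^{-1/2}(\Pi_\delta v^2)^{1/2}.
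\end{equation}
The derivatives of $\Pi_\delta v$ and of $V_i\Pi_\delta v$ along $V_I$, $I\ne0$, are at most $C\delta^{-\ell}\|g\|_\infty$. The same holds along $V_0$, because
\[
V_0\Pi_\delta v=\Pi_\delta g-\tfrac12\sum_jV_j^2\Pi_\delta v,\qquad V_0V_i=V_iV_0+[V_0,V_i].
\]
So $\Pi_\delta v$ and $V\Pi_\delta v$ are Lipschitz on $U$, with constant $C\delta^{-\ell}\|g\|_\infty$. To compare two nearby points $\xi,\xi'$, choose $\delta^{\ell+1/2}=|\xi-\xi'|$. This gives
\begin{equation}\label{hol}
\|v\|_{C^\alpha(U)}+\|Vv\|_{C^\alpha(U)}\le C\|g\|_\infty .
\end{equation}
Next apply \eqref{ks} at the point $\xi\in U$ to the function $g-g(\xi)$. The rescaled coefficients are uniformly bounded on a neighbourhood of $\overline U$, so $\E|g(\X_s)-g(\xi)|^2\le Cs^\alpha\|g\|_{C^\alpha}^2$. Hence $|V_iV_j\Pi_sg|\le Cs^{-1+\alpha/2}\|g\|_{C^\alpha}$, and
\begin{equation}\label{sch}
|V_iV_jv|\le C\|g\|_{C^\alpha}\quad\text{on }U .
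\end{equation}

By H\"ormander's theorem, the law of $X_s$ has a density for $s>0$. So the potential of $g$ is unchanged when $g$ is modified on a negligible set, and potentials converge pointwise under bounded a.e. convergence of $g$. By approximation, \eqref{split} and \eqref{hol} extend to bounded $g$ with compact support in $U$, and \eqref{sch} extends to H\"older $g$. In particular these potentials are continuous.

\step{2}{Proof of (i).} Let $v\in\W$ have compact support in $U$, and put $g=\A v$. For a test function $\varphi$, the function $\Pi_s^*\varphi$ is smooth and solves $\partial_s\Pi^*_s\varphi=\A^*\Pi_s^*\varphi$. So $\Pi_sv-v=\int_0^s\Pi_{s'}g\,ds'$ almost everywhere. Letting $s\to\infty$, we see that $v$ equals the potential of $g$ a.e., and hence everywhere by continuity. The Markov property gives (i) for such $v$, and cut-off functions give the general case.

\step{3}{Proof of (ii).} Let $U_a$ be the $a$-neighbourhood of $U'$, for small $a$, and put $N(a)=\sup_{U_a}|Vv|$. For $a<a'$ take a cut-off $\chi$ equal to $1$ on $U_a$ and supported in $U_{a'}$. Then
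\[
|\A(\chi v)|\le C(a'-a)^{-2}M+C(a'-a)^{-1}N(a').
\]
By Step 2, we may apply \eqref{split} to $\chi v$. With $\sqrt\delta=c(a'-a)$ and $c$ small, it gives
\[
N(a)\le\tfrac14N(a')+C(a'-a)^{-1}M .
\]
Iterating along $a_n=a_*(1-2^{-n-1})$, for a small fixed $a_*$, we get $N(a_*/2)\le CM$. Now \eqref{hol}, applied to $\chi v$ with a fixed cut-off, gives the H\"older estimate. With a smaller cut-off, $\A(\chi v)$ is bounded in $C^\alpha$ when $\A v$ is, and \eqref{sch} gives the last assertion. \hfill$\Box$

\subsection{Proof of Proposition \ref{liou}}

Let $H=\{y_1=0\}$. This is a subgroup of $G$, and left translations by $H$ preserve $y_1$ and $\hA$. So, for $\eta\in H$, the function $\Delta_\eta v(\xi)=v(\eta\xi)-v(\xi)$ solves the same problem as $v$. We show that it grows more slowly.

Fix a large $R_0$ and suppose first that $|v|\le1$ on $B_{R_0}$. Let $\xi\in B_1$ with $a=y_1>0$, and let $\eta\in H\cap B_1$. Lemma \ref{bar}(ii) gives $|\Delta_\eta v(\xi)|\le Ca$. At a point $\xi'$ with $y_1=a$, the set $\xi'B_a$ lies in $\{y_1>0\}$. So hypoellipticity and scaling give $|\hV_Iv(\xi')|\le Ca^{-\ell}$ for all $I$. Integrating along the path $\exp(s\log\eta)\,\xi$, $0\le s\le1$, we get $|\Delta_\eta v(\xi)|\le C|\eta|a^{-\ell}$. The two bounds together give
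\[
\sup_{B_1}|\Delta_\eta v|\le C|\eta|^{1/(\ell+1)}\sup_{B_{R_0}}|v| .
\]
Apply this to $v\circ\delta_R$ and $\delta_{1/R}\eta$, for a fixed $\eta\in H$. Since $|\delta_{1/R}\eta|\le|\eta|/R$, we obtain
\[
\sup_{B_R}|\Delta_\eta v|\le C_\eta R^{\gamma-1/(\ell+1)},\qquad R\ge1 .
\]
Let $n>(\ell+1)\gamma$. After $n$ differences the exponent is negative, so $\Delta_{\eta_1}\cdots\Delta_{\eta_n}v=0$ for all $\eta_1,\dots,\eta_n\in H$.

Every point of $G$ can be written uniquely as $\zeta e^{a\hV_1}$ with $\zeta\in H$ and $a=y_1$. This change of coordinates and its inverse are polynomial. For $a>0$, the function $\zeta\mapsto v(\zeta e^{a\hV_1})$ is smooth. By what precedes, it is annihilated by every product of $n$ right invariant fields of $H$. By homogeneity, a Euclidean derivative in $\zeta$ of weight at least $n\ell$ is a combination, with polynomial coefficients, of products of right invariant fields of total weight at least $n\ell$. Each such product has at least $n$ factors. Hence
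\[
v(\zeta e^{a\hV_1})=\sum_{j<n\ell}v_j(a,\zeta),
\]
where $v_j(a,\cdot)$ is a homogeneous polynomial of degree $j$ whose coefficients are smooth in $a>0$.

In these coordinates $\hV_1=\partial_a$. The other generators annihilate $a$, have polynomial coefficients and are homogeneous of positive weight. So each of them strictly lowers the degree in $\zeta$. The equation $\hA v=0$ thus expresses $\partial_a^2v_j$ as a combination of derivatives in $\zeta$ of the $v_i$ with $i>j$, with polynomial coefficients. By descending induction on $j$, every $v_j$ is a polynomial in $a$ as well. So $v$ is a polynomial on $\{y_1\ge0\}$, and the growth condition bounds its degree by $\gamma$. \hfill$\Box$

\end{document}
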